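\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\newtheorem{ex}[lem]{Example}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Systems of quadratic forms over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that $r$ quadratic forms over a totally imaginary number field
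have a nontrivial common zero once the number of variables exceeds
$16r\log_2r+282r$. Earlier bounds were quadratic in $r$, and the new one
is optimal up to a factor $O(\log r)$. The proof rests on a Hasse
principle which applies, in particular, to every smooth complete
intersection of $r$ quadrics in at least $4r+1$ variables.
\end{abstract}

\maketitle

\section*{Introduction}

For a field $F$, let $u_r(F)$ be the largest $n$ for which there are $r$
quadratic forms in $n$ variables over $F$ with no nontrivial common zero.
Suppose that $k$ is a totally imaginary number field. The Hasse--Minkowski
theorem gives $u_1(k)=4$, and Colliot-Th\'el\`ene, Sansuc and
Swinnerton-Dyer \cite{CTSS} proved that $u_2(k)=8$. Forms in disjoint sets
of variables show that $u_r(k)\geq 4r$ for all $r$.

In the other direction, Leep \cite{Leep} proved that $u_r(k)\leq 2r(r+1)$.
As far as we know, later refinements such as \cite{Mar} have changed only
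the lower order terms, and the exponent of growth of $u_r(k)$ has remained
undetermined. Linear bounds are available in two related settings.
Heath-Brown \cite{HB1} showed that $u_r(F)=4r$ if $F$ is a $p$-adic field
whose residue field is large in terms of $r$. For smooth complete
intersections of $r$ quadrics over $\QQ$, Rydin Myerson \cite{RM} proved
the Hasse principle in $n\geq 9r$ variables, where Birch's method
\cite{Birch} needs about $2r^2$. The first result excludes small primes,
and the second excludes systems in which some linear combination of the
forms has small rank.

We prove that $u_r(k)=O(r\log r)$ with an absolute constant (see
Theorem~\ref{main}), so that the exponent of growth is $1$. We do not
obtain a linear bound. The logarithm comes entirely from the places with
small residue field, and the global part of the argument has no such loss.
For smooth complete intersections over any number field, it gives the
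Hasse principle and weak approximation for $n\geq 4r+1$ (see
Theorem~\ref{smooth}).

Both parts of the proof are governed by an invariant $\tau$, which is a
weighted version of Derksen's $G$-stable rank \cite{Der}. The local part
uses minimal models, as in \cite{BL,HB1}, and tangent spaces to loci of
bounded rank, as in \cite{AKZ}. The global part uses the integral
inequalities of Eskin, Margulis and Mozes \cite{EMM}. Inequalities of this
type were applied to the theta sum of a single form in \cite{BGHM}. The
input that they need for a system is Proposition~\ref{one step}, where we
use stability to compare an integral with the volume of a bounded
algebraic graph. That comparison is in the spirit of Gressman's work on
affine curvature \cite{Gre}.

A \emph{system} is a tuple $Q=(Q_1,\dots,Q_r)$ of quadratic forms in $n$
variables over a field $F$. For $\lambda\in F^r$ we put
$Q_\lambda=\sum\lambda_lQ_l$, and we write $B_\lambda$ for the symmetric
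matrix with $Q_\lambda(x+y)-Q_\lambda(x)-Q_\lambda(y)=x^tB_\lambda y$. A
zero $x$ of $Q$ is \emph{nonsingular} if $B_\lambda x\neq0$ for all
$\lambda\neq0$. The systems $h^{-1}Q\circ g$, with $g\in\GL_n(F)$ and
$h\in\GL_r(F)$, are called \emph{equivalent} to $Q$. Implied constants may
depend on the system, on $\varepsilon$, and on any other data that have
been fixed.

\section{Weights and local zeros}

\begin{defn}
A \emph{weighting} of $Q$ consists of an equivalent system $Q'$ and
nonnegative real numbers $a_1,\dots,a_n,b_1,\dots,b_r$ such that $x_ix_j$
occurs in $Q'_l$ only if $a_i+a_j\geq b_l$. We set
\[\tau(Q)=\inf\frac{a_1+\dots+a_n}{b_1+\dots+b_r},\]
the infimum being taken over the weightings in which some $b_l$ is nonzero.
\end{defn}

For a given $Q'$ the possible weights form a rational polyhedral cone, so
integral weights give the same infimum. Taking $a_i=1$ and $b_l=2$ shows
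that $\tau(Q)\leq n/2r$. If $\Lambda\subset F^r$ and $U\subset F^n$ are
subspaces such that $Q_\lambda|_U=0$ for all $\lambda\in\Lambda$, then
weights in $\{0,1\}$ give
\begin{equation}\label{isotropic}
\codim U\geq\tau(Q)\dim\Lambda .
\end{equation}
In particular, the $Q_l$ are linearly independent if $\tau(Q)>0$.
Inequality \eqref{isotropic} has a converse, up to a factor of $2$.

\begin{lem}\label{converse}
If $\tau(Q)<t$, then there are subspaces $\Lambda\subset F^r$ and
$U\subset F^n$ such that $Q_\lambda|_U=0$ for all $\lambda\in\Lambda$ and
$\codim U<2t\dim\Lambda$.
\end{lem}
\begin{proof}
Choose a weighting with $\sum a_i<t\sum b_l$. We may assume that $Q'=Q$.
For $y>0$, let $\Lambda_y$ be spanned by the coordinate vectors with
$b_l>2y$, and let $U_y$ be spanned by those with $a_i\leq y$. Then
$Q_\lambda$ vanishes on $U_y$ for $\lambda\in\Lambda_y$. Since
\[\int_0^\infty(2t\dim\Lambda_y-\codim U_y)\,dy=t\sum b_l-\sum a_i>0,\]
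the integrand is positive for some $y$.
\end{proof}

\begin{lem}\label{base change}
If $F$ is perfect, then $\tau(Q)$ is unchanged by every extension of $F$.
\end{lem}
\begin{proof}
Extending the field cannot increase $\tau$. Whether given weights occur
over an algebraically closed extension of $F$ does not depend on that
extension. It therefore suffices to show that $\tau(Q_{\bar F})<u/v$
implies $\tau(Q)<u/v$, for positive integers $u,v$.

Let $\GL_n\times\GL_r$ act on triples consisting of a system, an
$n\times n$ matrix and a scalar by
\[(Q',M,z)\cdot(g,h)=\bigl(h^{-1}Q'\circ g,\ Mg,\
z\det(g)^{-v}\det(h)^u\bigr).\]
Consider a one-parameter subgroup, diagonalized with exponents $a_i$ and
$b_l$. The point $(Q,I,1)$ has a limit in $\{z=0\}$ along this subgroup
exactly when three conditions hold: all $a_i$ are nonnegative, $x_ix_j$
occurs in the $l$th form in the diagonalizing bases only if
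$a_i+a_j\geq b_l$, and $v\sum a_i<u\sum b_l$. By assumption, such a
subgroup exists over $\bar F$.

We now use Kempf's theorem \cite[Corollary~4.3]{Kempf}: for an action of a
connected reductive group on an affine variety over a perfect field, if
the orbit closure of a rational point meets a closed invariant subvariety,
then the point has a limit in that subvariety along a one-parameter
subgroup defined over the ground field. The resulting subgroup is
diagonalizable over $F$. Replacing any negative $b_l$ by $0$, we obtain a
weighting over $F$ with $\sum a_i<(u/v)\sum b_l$.
\end{proof}

\begin{lem}\label{restriction}
Let $Q$ be a system over a number field $k$ of degree $d$, and let
$\tilde Q$ be the system of $dr$ forms in $dn$ variables over $\QQ$
obtained by restriction of scalars. Then $\tau(\tilde Q)\geq\tau(Q)$.
\end{lem}
\begin{proof}
Over $\bar\QQ$, the system $\tilde Q$ is equivalent to the union of the
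conjugates of $Q$, written in disjoint sets of variables. By
Lemma~\ref{base change}, it is enough to show that such a union of two
systems $Q',Q''$ over $\bar\QQ$ has $\tau\geq\min(\tau(Q'),\tau(Q''))$.

Write $V'\oplus V''$ for its space of variables and $W'\oplus W''$ for its
space of vectors $\lambda$. A weighting amounts to an increasing
filtration $V_x$ of the first space and a decreasing filtration $W_z$ of
the second, with jumps at the $a_i$ and the $b_l$, such that $V_x$ and
$V_y$ are orthogonal for $B_\lambda$ whenever $\lambda\in W_z$ and
$z>x+y$. For fixed weights, this is a closed condition on a product of
flag varieties. It is preserved by the action of $\mathbb G_m$ with weight
$1$ on $V''$, weight $-2$ on $W''$, and weight $0$ on $V'$ and $W'$. Hence
the same weights occur for filtrations fixed by $\mathbb G_m$. These are
direct sums of filtrations of the summands, so the weighting is the union
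of a weighting of $Q'$ and one of $Q''$.
\end{proof}

\begin{ex}[Smooth complete intersections]\label{discriminant}
Suppose that $F$ has characteristic $0$, that $r<n$, and that every
nontrivial zero of $Q$ over $\bar F$ is nonsingular. Then $\tau(Q)=n/2r$.
Indeed, the systems with a nontrivial singular zero form an irreducible
hypersurface \cite{Ben}. Its equation $D$ is a semi-invariant, of degree
$e$ say, and by considering scalar matrices we see that
\[D(h^{-1}Q\circ g)=\det(g)^{2e/n}\det(h)^{-e/r}D(Q).\]
For an integral weighting, the forms
$t^{-b_l}Q'_l(t^{a_1}x_1,\dots,t^{a_n}x_n)$ are polynomial in $t$, and so
is the value of $D$ on them. As $D(Q')\neq0$, this gives
$\frac2n\sum a_i\geq\frac1r\sum b_l$.
\end{ex}

\begin{ex}[Pencils of large rank]\label{pencil}
If $\rk B_\lambda>8r$ for all nonzero $\lambda\in F^r$, then $\tau(Q)>2$.
Otherwise Lemma~\ref{converse}, with $t$ slightly larger than $2$, gives
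$\Lambda\neq0$ and $U$ with $\codim U\leq4\dim\Lambda\leq4r$. But
$\rk B_\lambda\leq2\codim U$ for $\lambda\in\Lambda$.
\end{ex}

The next lemma expresses a lower bound for $\tau$ in metric terms. We
will use it at both finite and infinite places.

\begin{lem}\label{minor}
Let $F=\RR$ and $K=\mathrm O(n)$, or let $F$ be a $p$-adic field with ring
of integers $\OO$ and $K=\GL_n(\OO)$. Suppose that $\tau(Q)\geq1/s>0$.
Then there is a $c>0$ with the following property. For all $g\in K$ and
$w_1,\dots,w_n\in(0,1]$, there are $r$ monomials $x_{i_l}x_{j_l}$ such
that
\[\prod_{l=1}^r w_{i_l}w_{j_l}\geq(w_1\cdots w_n)^s,\]
and such that the $r\times r$ matrix of their coefficients in $Q\circ g$
has determinant of absolute value at least $c$.
\end{lem}
\begin{proof}
Fix $g$, and let $v_{ij}\in F^r$ be the coefficient of $x_ix_j$ in
$Q\circ g$. These vectors span $F^r$. Put $a_i=-\log w_i$. Go through the
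$v_{ij}$ in order of increasing $a_i+a_j$, keeping each one that is
independent of its predecessors. This gives a basis $v_{i_lj_l}$. With
$b_l=a_{i_l}+a_{j_l}$, each $v_{ij}$ is a combination of basis vectors for
which $b_l\leq a_i+a_j$. So in this basis of $F^r$ we have a weighting,
and $\sum b_l\leq s\sum a_i$, which is the displayed inequality.

The finitely many nonzero maximal minors of $(v_{ij})$ stay bounded away
from $0$ on a neighborhood of $g$. The same choices of monomials therefore
work on that neighborhood, with one constant $c$. We conclude by the
compactness of $K$.
\end{proof}

We turn to finite fields. The main point is that few of the $B_\lambda$
have small rank, even when the field is small.

\begin{lem}\label{count}
Let $Q$ be a system over $\FF_q$ with $\tau(Q)\geq c+1$, where $c>0$. The
number of nonzero $\lambda\in\FF_q^r$ with $\rk B_\lambda\leq\rho$ is zero
if $\rho<c$, and is at most $(q^5r)^{\rho/c}$ otherwise.
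\end{lem}
\begin{proof}
Let $Z\subset\PP^{r-1}$ be an irreducible variety of dimension $j-1$ over
$\bar\FF_q$, and let $\sigma$ be the largest rank of $B_\lambda$ on $Z$. We
claim that
\begin{equation}\label{generic rank}
\sigma\geq cj.
\end{equation}
Choose a smooth point $\lambda$ of the cone over $Z$ with
$\rk B_\lambda=\sigma$, and let $\Lambda$ be the tangent space there.
Differentiating the minors of size $\sigma+1$ shows that $B_\mu$ restricts
to the zero bilinear form on $\ker B_\lambda$ for every $\mu\in\Lambda$.
The restriction of $Q_\mu$ to $\ker B_\lambda$ is thus zero in odd
characteristic, and the square of a linear form in characteristic $2$. In
either case, all these $Q_\mu$ vanish on a common subspace of codimension
at most $\sigma+j$. Now \eqref{generic rank} follows from
\eqref{isotropic} and Lemma~\ref{base change}. The case $j=1$ gives the
first assertion.

Suppose that $y=\rho/c\geq1$, and let $\Sigma\subset\PP^{r-1}(\FF_q)$ be
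the set of points with $\rk B_\lambda\leq\rho$. Put
\[M_j=\sup_Z\frac1{\deg Z}\sum_{\lambda\in\Sigma}\mult_\lambda Z,\]
where $Z$ runs over the irreducible varieties of dimension $j-1$. Then
$M_1\leq1$ and $M_r=|\Sigma|$. Let $j\geq2$, and let $D$ be a hypersurface
of degree $e$ which does not contain $Z$ and has multiplicity at least $m$
at every point of $\Sigma$. The cycle $D\cdot Z$ has degree $e\deg Z$, and
its multiplicity at $\lambda\in\Sigma$ is at least $m\mult_\lambda Z$
\cite[Section~12.4]{Ful}. So the quantity attached to $Z$ above is at most
$(e/m)M_{j-1}$.

We make two choices of $D$. One of the forms
$\lambda_a^q\lambda_b-\lambda_a\lambda_b^q$ is nonzero on $Z$, so
$M_j\leq(q+1)M_{j-1}$. If $j>y$, we may instead take a
$\sigma\times\sigma$ minor of $B_\lambda$ which is nonzero on $Z$. It
vanishes to order at least $\sigma-\rho$ on $\Sigma$, so
\eqref{generic rank} gives $M_j\leq\frac j{j-y}M_{j-1}$. We use the first
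bound for $j\leq2y$ and the second for $j>2y$. Since
\[\prod_{2y<j\leq r}\frac j{j-y}
\leq\exp\Bigl(y\sum_{2y<j\leq r}\frac1{j-y}\Bigr)
\leq\exp(1+y\log r)\leq 3r^y,\]
we obtain $(q-1)|\Sigma|\leq3(q+1)^{2y}r^y\leq(q^5r)^y$.
\end{proof}

\begin{prop}\label{finite}
A system over $\FF_q$ with $\tau(Q)\geq70+4\log_qr$ has a nonsingular
zero.
\end{prop}
\begin{proof}
Apply Lemma~\ref{count} with $c=69+4\log_qr$. Then
$(q^5r)^{1/c}\leq q^{1/4}$, and so
\[\eta:=\sum_{\lambda\neq0}q^{-\rk(B_\lambda)/3}
\leq\sum_{\rho\geq69}2^{-\rho/12}<\frac13 .\]
Let $\psi$ be a nontrivial additive character of $\FF_q$. If the polar
form of a quadratic form $f$ has rank $\rho$, the average of $\psi(f(x))$
has absolute value at most $q^{-\rho/2}\leq q^{-\rho/3}$. By orthogonality
of characters, $Q$ has at least $(1-\eta)q^{n-r}$ zeros.

Restriction to a subspace of codimension $\rho$ lowers the rank of each
$B_\mu$ by at most $2\rho$. By orthogonality again, such a subspace
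contains at most
\[q^{n-\rho-r}\sum_\mu q^{(2\rho-\rk B_\mu)/3}
=(1+\eta)q^{-\rho/3}q^{n-r}\]
zeros of $Q$. Every singular zero lies in $\ker B_\lambda$ for some
nonzero $\lambda\in\FF_q^r$, so there are at most $\eta(1+\eta)q^{n-r}$ of
them. Finally, $\eta(1+\eta)<1-\eta$.
\end{proof}

\begin{prop}\label{local}
Let $F$ be a $p$-adic field with residue field $\FF_q$. A system over $F$
with $\tau(Q)\geq141+8\log_qr$ has a nonsingular zero.
\end{prop}
\begin{proof}
Let $t=\lfloor\tau(Q)\rfloor$, let $v$ be the normalized valuation, and
let $\pi$ be a uniformizer. Consider the pairs
$(g,h)\in\GL_n(F)\times\GL_r(F)$ for which $g$ and $h^{-1}Q\circ g$ have
coefficients in $\OO$. We claim that the integer
\[\phi(g,h)=t\,v(\det h)-v(\det g)\]
is bounded above. Multiplying $g$ on the right by an element of
$\GL_n(\OO)$, we may write $g=g_0\operatorname{diag}(\pi^{a_i})$ with
$g_0\in\GL_n(\OO)$ and $a_i\geq0$. By Lemma~\ref{minor} with
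$w_i=|\pi|^{a_i}$, some maximal minor of the coefficient matrix of
$Q\circ g$ has valuation at most $v(\det g)/t+O(1)$. This minor is
divisible by $\det h$, which proves the claim.

Choose $(g,h)$ maximizing $\phi$, and let $\bar Q$ be the reduction of
$h^{-1}Q\circ g$. Suppose that $\tau(\bar Q)<t/2$. By
Lemma~\ref{converse}, after changes of bases over $\OO$, the first $j$
forms of $\bar Q$ vanish on $x_1=\dots=x_m=0$ for some $j$ and some
$m<tj$. Multiplying these variables by $\pi$ and dividing these forms by
$\pi$ preserves integrality and increases $\phi$ by $tj-m$, a
contradiction. Hence $\tau(\bar Q)\geq t/2\geq70+4\log_qr$. By
Proposition~\ref{finite}, $\bar Q$ has a nonsingular zero, and this lifts
by Hensel's lemma.
\end{proof}

\section{Lattices and rational zeros}

Until Theorem~\ref{hasse}, $Q$ is a system with integer coefficients and
$\tau(Q)>0$. We put $s=1/\tau(Q)$, so that $sn\geq2r$. By
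Lemma~\ref{base change}, $\tau(Q)$ is the same over $\QQ$ and over $\RR$.

\begin{lem}\label{gram}
Let $X$ and $Y$ be positive definite $n\times n$ matrices with eigenvalues
at most $2$. Then the quadratic form
$\gamma\mapsto\tr(B_\gamma XB_\gamma Y)$ on $\RR^r$ is positive definite,
with determinant $\gg(\det X\det Y)^{s/2}$ uniformly in $X$ and $Y$.
\end{lem}
\begin{proof}
Write $X=E\operatorname{diag}(\xi_i)E^t$ and
$Y=E\operatorname{diag}(\xi'_i)E^t$ with $E$ invertible, and put
$Z=E\operatorname{diag}(\sqrt{\xi_i\xi'_i})E^t$. Then $Z\leq(X+Y)/2$ and
$(\det Z)^2=\det X\det Y$. The matrix $(m_{ij})=E^tB_\gamma E$ is
symmetric, so
\[\tr(B_\gamma XB_\gamma Y)
=\sum_{i,j}m_{ij}^2\,\frac{\xi_i\xi'_j+\xi_j\xi'_i}2
\geq\tr(B_\gamma ZB_\gamma Z).\]
Now write $Z=2g\operatorname{diag}(w_i^2)g^t$ with $g\in\mathrm O(n)$ and
$w_i\in(0,1]$. Then
\[\tr(B_\gamma ZB_\gamma Z)=4\sum_{i,j}w_i^2w_j^2(g^tB_\gamma g)_{ij}^2 .\]
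Keeping only the $r$ terms provided by Lemma~\ref{minor}, we get a smaller
form whose determinant is $\gg(w_1\cdots w_n)^{2s}\gg(\det Z)^s$.
\end{proof}

\begin{defn}
For $T\geq1$ and $\beta\in\RR^r$, define automorphisms of
$\RR^{2n}=\RR^n\times\RR^n$ by
\[g_T(x,y)=(T^{-1}x,Ty),\qquad u_\beta(x,y)=(x,y+B_\beta x).\]
For an automorphism $g$ and a subspace $H$, let $J(g,H)$ be the factor by
which $g\colon H\to gH$ multiplies Euclidean volume, with $J(g,0)=1$.
\end{defn}

We have $u_\beta u_\gamma=u_{\beta+\gamma}$ and
$g_Tu_\beta=u_{T^2\beta}g_T$.

\begin{prop}\label{one step}
There is a constant $C\geq1$ such that, for all $T\geq1$ and all subspaces
$H\subset\RR^{2n}$,
\[\int_{[0,1]^r}J(g_Tu_\beta,H)^{-s}\,d\beta\leq C\,T^{sn-2r}.\]
\end{prop}
\begin{proof}
All constants in this proof are independent of $T$ and $H$. Let
$\Pi=\Pi(\beta)$ be the orthogonal projection onto $H_\beta=g_Tu_\beta H$.
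Its entries lie in $[-1,1]$, and they are rational functions of $\beta$ of
degree at most $4n$. Consider the quadratic form
\[G_\beta(\gamma)=|\gamma|^2+\|\partial_\gamma\Pi\|^2,\]
where $\|\cdot\|$ is the Hilbert--Schmidt norm. Lemma~\ref{volume},
applied to $\beta\mapsto(\beta,\Pi(\beta))$, gives
\begin{equation}\label{graph}
\int_{[0,1]^r}(\det G_\beta)^{1/2}\,d\beta\ll1 .
\end{equation}
We will bound the integrand from below.

Let $i=\dim H$. Choose an orthonormal basis $(x_j,y_j)$, $1\leq j\leq i$,
of $H_\beta$ which diagonalizes the form $|x|^2$. The $x_j$ are then
mutually orthogonal, and so are the $y_j$. Put $c_j=|x_j|$, so that
$|y_j|^2=1-c_j^2$, and set
\[X_0=\sum_jx_jx_j^t,\qquad Y_0=I-\sum_jy_jy_j^t .\]
These are the upper left block of $\Pi$ and the lower right block of
$I-\Pi$, so their eigenvalues lie in $[0,1]$. With
$N_\gamma(x,y)=(0,B_\gamma x)$, we have
$H_{\beta+\gamma}=(I+T^2N_\gamma)H_\beta$. Hence $\partial_\gamma\Pi$ is
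the sum of $T^2(I-\Pi)N_\gamma\Pi$ and its transpose, and
\[\|\partial_\gamma\Pi\|^2=2T^4\|(I-\Pi)N_\gamma\Pi\|^2
=2T^4\tr(B_\gamma X_0B_\gamma Y_0).\]
Put $X=X_0+T^{-4}I$ and $Y=Y_0+T^{-4}I$. Replacing $X_0,Y_0$ by $X,Y$
increases the trace by at most $3T^{-4}\|B_\gamma\|^2$. Therefore
$G_\beta(\gamma)\gg T^4\tr(B_\gamma XB_\gamma Y)$, and Lemma~\ref{gram}
gives
\begin{equation}\label{jacobian}
(\det G_\beta)^{1/2}\gg T^{2r}(\det X\det Y)^{s/4}.
\end{equation}

Let $A=\prod_j(c_j^2+T^{-4})$. The identity $\det(I+MN)=\det(I+NM)$ shows
that
\[\det X=T^{-4(n-i)}A,\qquad \det Y=(1+T^{-4})^{n-i}A,\]
whether or not $i\leq n$. Since $u_\beta$ and its inverse are bounded on
$[0,1]^r$, we also have
\[J(g_Tu_\beta,H)^{-1}\ll J(g_T^{-1},H_\beta)
=\prod_j\bigl(T^2c_j^2+T^{-2}(1-c_j^2)\bigr)^{1/2}\leq T^iA^{1/2}.\]
Thus $\det X\det Y\gg T^{-4n}J(g_Tu_\beta,H)^{-4}$. Substituting this in
\eqref{jacobian} and using \eqref{graph} completes the proof.
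\end{proof}

\begin{defn}
Let $L\subset\RR^{2n}$ be a lattice of covolume $1$. For a subspace $H$
spanned by vectors of $L$, let $d(H)$ be the covolume of $L\cap H$ in $H$,
with $d(0)=1$. We put
\[\hgt_i(L)=\max_{\dim H=i}d(H)^{-1},\qquad
\hgt(L)=\max_{0\leq i\leq2n}\hgt_i(L).\]
\end{defn}

The passage from subspaces to lattices follows the method of
\cite[Section~5]{EMM}.

\begin{prop}\label{mean}
For $\varepsilon>0$ and $P\geq1$ we have
\[\int_{[0,1]^r}\hgt(g_Pu_\alpha\ZZ^{2n})^s\,d\alpha
\ll P^{sn-2r+\varepsilon}.\]
\end{prop}
\begin{proof}
Fix $T>1$ with $T^\varepsilon\geq2C$, and put $M=CT^{sn-2r}\geq1$. Choose
$\omega$ such that $J(g_Tu_\beta,H)\geq\omega^{-1}$ for all $H$ and all
$\beta\in[0,1]^r$.

Let $L$ be a lattice of covolume $1$, and let $H_0$ attain $\hgt_i(L)$. If
$H\neq H_0$ is another subspace of dimension $i$ spanned by vectors of
$L$, then $\dim(H\cap H_0)=i-j$ with $j\geq1$. By the inequality
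$d(H)d(H_0)\geq d(H\cap H_0)d(H+H_0)$ \cite[Lemma~5.6]{EMM},
\[d(H)^{-2}\leq d(H)^{-1}d(H_0)^{-1}\leq\hgt_{i-j}(L)\hgt_{i+j}(L).\]
We apply Proposition~\ref{one step} to $H_0$, and this bound to all other
$H$. The result is
\[\int_{[0,1]^r}\hgt_i(g_Tu_\beta L)^s\,d\beta\leq M\hgt_i(L)^s
+\omega^s\max_{j\geq1}\bigl(\hgt_{i-j}(L)\hgt_{i+j}(L)\bigr)^{s/2},\]
where the last term is absent for $i=0$ and $i=2n$.

For $0<\eta<1$, put $f(L)=\sum_i\eta^{i(2n-i)}\hgt_i(L)^s$. The exponent
of $\eta$ at $i$ exceeds the mean of the exponents at $i-j$ and $i+j$ by
$j^2$. So
$\eta^{i(2n-i)}(\hgt_{i-j}(L)\hgt_{i+j}(L))^{s/2}\leq\eta f(L)$. If we fix
$\eta$ with $2n\omega^s\eta\leq1$, it follows that for every $L$,
\[\int_{[0,1]^r}f(g_Tu_\beta L)\,d\beta\leq2Mf(L)
\leq T^{sn-2r+\varepsilon}f(L).\]
We iterate this $\ell$ times, starting from $\ZZ^{2n}$. We have
\[g_Tu_{\beta_\ell}\cdots g_Tu_{\beta_1}=g_{T^\ell}u_\alpha,\qquad
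\alpha=\beta_1+T^{-2}\beta_2+\dots+T^{2-2\ell}\beta_\ell .\]
The lattice $u_\alpha\ZZ^{2n}$ depends only on $\alpha$ modulo $\ZZ^r$.
Integrating first over $\beta_1$, we obtain
\[\int_{[0,1]^r}f(g_{T^\ell}u_\alpha\ZZ^{2n})\,d\alpha
\leq T^{\ell(sn-2r+\varepsilon)}f(\ZZ^{2n}).\]
Since $\hgt^s\ll f$, this is the assertion for $P=T^\ell$. Changing $P$ by
a factor at most $T$ changes both sides by bounded factors.
\end{proof}

We can now count zeros. Fix $x_0\in\ZZ^n$, an integer $m\geq1$, and a
nonzero smooth function $w\geq0$ of compact support on $\RR^n$. Let $N(P)$
be the sum of $w(x/P)$ over the zeros $x\in x_0+m\ZZ^n$ of $Q$.

\begin{thm}\label{asymptotic}
Suppose that $\tau(Q)>2$. Then there are $c\geq0$ and $\delta>0$ such that
\[N(P)=cP^{n-2r}+O(P^{n-2r-\delta}).\]
The constant $c$ is positive if $Q$ has a nonsingular real zero at which
$w>0$, and a nonsingular zero in $x_0+m\ZZ_p^n$ for every prime $p$.
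\end{thm}
\begin{proof}
We use the notation $S(\alpha)$, $S_{q,a}$, $I(\gamma)$ and $\mathfrak M$
of Section~\ref{appendix}, so that
$N(P)=\int_{[0,1]^r}S(\alpha)\,d\alpha$. Put $\theta=2s$, which is less
than $1$. Lemma~\ref{arcs}(1) and Proposition~\ref{mean} give
\begin{equation}\label{moment}
\int_{[0,1]^r}|S(\alpha)|^\theta\,d\alpha\ll P^{\theta n-2r+\varepsilon}.
\end{equation}
Choose the parameter $\Delta$ of the major arcs so small that
$(2r+1)\Delta<\theta(1-2\Delta)$. By Lemma~\ref{arcs}(2) and
\eqref{moment}, the integral of $|S|$ outside $\mathfrak M$ is
\[\ll P^{(1-\theta)(n-\Delta/4n)}P^{\theta n-2r+\varepsilon}
=P^{n-2r-(1-\theta)\Delta/4n+\varepsilon},\]
which is acceptable for small $\varepsilon$.

Put $R=P^\Delta$. The measure of $\mathfrak M$ is $O(R^{2r+1}P^{-2r})$.
Restricting \eqref{moment} to $\mathfrak M$ and inserting
Lemma~\ref{arcs}(3), we find by the choice of $\Delta$ that
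\[\Bigl(\sum_{q\leq R}\sum_a|S_{q,a}|^\theta\Bigr)
\Bigl(\int_{|\gamma|\leq R}|I(\gamma)|^\theta\,d\gamma\Bigr)
\ll R^\varepsilon\]
for every $\varepsilon>0$ and all large $R$. Both factors are $\gg1$,
because $S_{1,0}$ and $I(0)$ are nonzero, so both are $\ll R^\varepsilon$.
Combining this with Lemma~\ref{arcs}(4) on dyadic ranges gives
\[\sum_{q>R}\sum_a|S_{q,a}|+\int_{|\gamma|>R}|I(\gamma)|\,d\gamma
\ll R^{-(1-\theta)/2+\varepsilon}.\]
Thus $\mathfrak S=\sum_{q,a}S_{q,a}$ and $\mathfrak I=\int I$ converge
absolutely, with a power saving. Integrating Lemma~\ref{arcs}(3) over
$\mathfrak M$ now gives the asymptotic formula, with
$c=\mathfrak S\mathfrak I$.

By the Chinese remainder theorem, $m^n\mathfrak S$ is the absolutely
convergent product of the local densities
\[\sigma_p=\lim_{\ell\to\infty}p^{\ell(r-n)}\,
\#\{y\bmod p^\ell: Q(x_0+my)\equiv0\bmod p^\ell\}.\]
Hensel's lemma shows that $\sigma_p>0$ if there is a nonsingular zero in
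$x_0+m\ZZ_p^n$. Since $I$ is integrable, the image of the measure $w\,dx$
under $Q$ has a continuous density, whose value at $0$ is $\mathfrak I$.
By the implicit function theorem, this value is positive if $w>0$ at a
nonsingular real zero.
\end{proof}

\begin{thm}\label{hasse}
Let $Q$ be a system over a number field $k$ with $\tau(Q)>2$. Then the
variety in $\PP^{n-1}$ of nonsingular zeros of $Q$ satisfies the Hasse
principle and weak approximation.
\end{thm}
\begin{proof}
Suppose that we are given a nonsingular zero over each completion of $k$.
Let $\tilde Q$ be the restriction of scalars of $Q$, scaled to have
integer coefficients. Then $\tau(\tilde Q)>2$ by Lemma~\ref{restriction}.
The given points define nonsingular zeros $x_\infty$ and $x_p$ of
$\tilde Q$ over $\RR$ and over each $\QQ_p$, and we may scale the $x_p$ to
be integral.

Let $m$ be a product of large powers of finitely many prescribed primes.
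Choose an integral vector $x_0$ congruent to $x_p$ modulo $m\ZZ_p$ for
each $p\mid m$, and a weight $w$ supported near $x_\infty$ with
$w(x_\infty)>0$. For large $P$, Theorem~\ref{asymptotic} gives an integral
zero $x\equiv x_0\bmod m$ with $x/P$ near $x_\infty$. This is a
nonsingular zero of $Q$ over $k$. Its image in $\PP^{n-1}$ approximates
the given points at the infinite places and at the places dividing $m$.
\end{proof}

\begin{thm}\label{smooth}
Let $k$ be a number field, and let $X\subset\PP^{n-1}_k$ be a smooth
complete intersection of $r$ quadrics with $n\geq4r+1$. Then $X$ satisfies
the Hasse principle and weak approximation.
\end{thm}
\begin{proof}
By Example~\ref{discriminant} we have $\tau=n/2r>2$, so
Theorem~\ref{hasse} applies.
\end{proof}

For $r=1$ this is classical. For $r=2$ it is contained in \cite{CTSS}, and
Heath-Brown \cite{HB2} has treated $n=8$ as well. By Example~\ref{pencil},
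Theorem~\ref{hasse} also applies whenever $\rk B_\lambda>8r$ for all
nonzero $\lambda\in k^r$. For $k=\QQ$, Schmidt \cite{Sch} required rank of
order $r^2$ for rational $\lambda$, and Rydin Myerson \cite{RM} required
rank greater than $8r$ for all nonzero real $\lambda$.

In our last theorem, nothing is assumed about the forms.

\begin{thm}\label{main}
Let $k$ be a totally imaginary number field, and let $\kappa\geq2$ be the
least cardinality of a residue field of $k$. Then, for every $r\geq1$,
\[4r\leq u_r(k)\leq r\,(282+16\log_\kappa r).\]
In particular, $\log u_r(k)/\log r$ tends to $1$ as $r\to\infty$.
\end{thm}
\begin{proof}
For the lower bound, take $r$ copies of an anisotropic quaternary form in
disjoint sets of variables.

For the upper bound, put $t=141+8\log_\kappa r$. We show by induction on
$r'\leq r$ that a system $Q$ of $r'$ forms in $n>2tr'$ variables has a
nontrivial zero. This is clear for $r'=0$, so let $r'\geq1$.

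Suppose first that $\tau(Q)<t$. Take $\Lambda$ and $U$ as in
Lemma~\ref{converse}, and let $j=\dim\Lambda\geq1$. On $U$ the system
reduces to $r'-j$ forms, and $\dim U>2t(r'-j)$. The induction hypothesis
gives a nontrivial zero in $U$.

Suppose now that $\tau(Q)\geq t$. By Lemma~\ref{base change} and
Proposition~\ref{local}, $Q$ has a nonsingular zero over the completion of
$k$ at every finite place. In particular, its variety of nonsingular zeros
is nonempty, so it also has points at the infinite places, all of which
are complex. As $t>2$, Theorem~\ref{hasse} gives a nonsingular zero over
$k$.
\end{proof}

\begin{rem}
We have not decided whether $u_r(k)=O(r)$ for fixed $k$. The argument
reduces this to a local question. If there is an absolute constant $t>2$
such that every system over a $p$-adic field with $\tau\geq t$ has a
nonsingular zero, then the proof above gives $u_r(k)\leq2tr$.
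Proposition~\ref{local} shows that $t=149$ works whenever the residue
field has at least $r$ elements.
\end{rem}

\section{Appendix: Volumes and exponential sums}\label{appendix}

We collect here the standard estimates that were used above.

\begin{lem}\label{volume}
Let $\varphi\colon[0,1]^r\to[-1,1]^M$ be a map whose coordinates are
quotients of polynomials of degree at most $D$, with denominators that do
not vanish on the cube. Then
\[\int_{[0,1]^r}\det(d\varphi^t\,d\varphi)^{1/2}\leq\binom Mr(2D)^r .\]
\end{lem}
\begin{proof}
By the Cauchy--Binet formula, the integrand is at most the sum of the
absolute values of the Jacobians of the maps $[0,1]^r\to[-1,1]^r$ given by
$r$ coordinates of $\varphi$. By B\'ezout's theorem, each fiber of such a
map contains at most $D^r$ points at which the Jacobian is nonzero. The
change of variables formula gives the result.
\end{proof}

Let $Q$ be a system of linearly independent forms with integer
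coefficients, and fix $x_0$, $m$ and $w$ as in Theorem~\ref{asymptotic}.
With $e(z)=\exp(2\pi iz)$, put
\begin{gather*}
S(\alpha)=\sum_{x\in x_0+m\ZZ^n}w(x/P)\,e(Q_\alpha(x)),\qquad
I(\gamma)=\int_{\RR^n}w(x)\,e(Q_\gamma(x))\,dx,\\
S_{q,a}=(qm)^{-n}\sum_{y\bmod q}e\bigl(Q_a(x_0+my)/q\bigr).
\end{gather*}
Here $a$ runs over the vectors in $(\ZZ/q\ZZ)^r$ with
$\gcd(a_1,\dots,a_r,q)=1$. For fixed $0<\Delta<1/4$, let
$\mathfrak M\subset\RR^r/\ZZ^r$ be the union of the arcs
$|\alpha-a/q|\leq P^{\Delta-2}$ with $q\leq P^\Delta$. These arcs are
disjoint for large $P$.

\begin{lem}\label{arcs}
For large $P$, the following hold.
\begin{enumerate}
\item $|S(\alpha)|^2\ll P^n\hgt(g_Pu_{m^2\alpha}\ZZ^{2n})$.
\item If $\alpha\notin\mathfrak M$, then $|S(\alpha)|\leq P^{n-\Delta/4n}$.
\item If $q\leq P^\Delta$ and $|\gamma|\leq P^{\Delta-2}$, then
\[S(a/q+\gamma)=P^nS_{q,a}I(P^2\gamma)+O(P^{n-1+2\Delta}).\]
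\item $S_{q,a}\ll q^{-1/2}$ and $I(\gamma)\ll|\gamma|^{-1/2}$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $L=g_Pu_{m^2\alpha}\ZZ^{2n}$, with successive minima
$\mu_1\leq\dots\leq\mu_{2n}$. By Minkowski's second theorem and the
existence of reduced bases \cite{Cas}, we have
$\hgt(L)\asymp\prod_j\max(1,\mu_j^{-1})$, and $L$ has
$O(\rho^{2n}\hgt(L))$ vectors of length at most $\rho$ for $\rho\geq1$.
Since the $Q_l$ are independent, there is also an integer $q_0\geq1$ such
that each $q_0\alpha_l$ is a fixed integral linear combination of the
entries of $B_\alpha$.

(1) Expand $|S(\alpha)|^2$ as a sum over pairs $x$, $x+mz$, where
$|z|\ll P$. For fixed $z$ the phase is linear in $x$, and Poisson
summation gives
\[|S(\alpha)|^2\ll P^n\sum_{|z|\ll P}\ \sum_{v\in\ZZ^n}
\bigl(1+P|v+m^2B_\alpha z|\bigr)^{-2n-1}
\ll P^n\sum_{\xi\in L}(1+|\xi|)^{-2n-1}.\]
The last sum is $O(\hgt(L))$.

(2) Put $\delta=\Delta/4n$, and suppose that $|S(\alpha)|>P^{n-\delta}$.
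Then $\hgt(L)\gg P^{n-2\delta}$. Every nonzero vector of $L$ has length at
least $1/P$. The maps $g_P$ and $u_{m^2\alpha}$ preserve the standard
symplectic form, which is therefore integral on $L$. So the vectors of
length less than $1$ span an isotropic subspace, and $\mu_{n+1}\geq1$. It
follows that $\mu_n\ll P^{2\delta-1}$. In other words, there are $n$
independent vectors $(z_j,v_j)\in\ZZ^{2n}$ with
\[|z_j|\ll P^{2\delta},\qquad |v_j+m^2B_\alpha z_j|\ll P^{2\delta-2}.\]
The $z_j$ are themselves independent. Otherwise they would satisfy an
integral relation with coefficients $O(P^{2n\delta})$, and the same
combination of the $v_j$ would be an integral vector of length less than
$1$.

Let $E$ be the matrix with columns $z_j$. Multiplying by its adjugate, we
see that $m^2\det(E)B_\alpha$ is within $O(P^{2n\delta-2})$ of an integral
matrix. Thus $q=q_0m^2|\det E|$ is $O(P^{\Delta/2})$, and $q\alpha$ is
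within $O(P^{\Delta/2-2})$ of $\ZZ^r$. Hence $\alpha\in\mathfrak M$ for
large $P$.

(3) Split the sum into residue classes modulo $qm$, and compare each part
with an integral. The gradient of $w(x/P)e(Q_\gamma(x))$ is
$O(P^{\Delta-1})$, so the total error is $O(qP^{n-1+\Delta})$.

(4) Differencing shows that $|S_{q,a}|^2$ is at most the proportion of
$z\bmod q$ with $m^2B_az\equiv0\bmod q$. The additive order of $m^2B_a$
modulo $q$ is at least $q/(q_0m^2)$. Its image has at least that many
elements, so the proportion is $O(1/q)$. For the integral, $B_\gamma$ has
an eigenvalue of absolute value $\gg|\gamma|$, and we apply van der
Corput's second derivative estimate along a corresponding eigenvector.
\end{proof}

\end{document}
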